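\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ls}{\lesssim}
\newcommand{\bU}{\bar U}

\begin{document}

\title{\textbf{Soliton resolution and bubble collisions for the critical nonlinear boundary diffusion problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the extinction profile of every positive solution of the nonlinear boundary diffusion equation at the critical Sobolev exponent, for a generic coercive potential in dimension $n\ge5$. No energy bound or symmetry is assumed. After rescaling, the solution is asymptotic in uniform relative error to one steady state plus finitely many bubbles whose centers converge. If the limit points avoid an explicit hypersurface, exactly two laws are possible. Either the bubbles stay apart and have scale of order $\tau^{-1}$, or some of them collide and the largest scale is of order $\tau^{-(n-2)/n}$. Both laws occur on every domain.
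\end{abstract}

\tableofcontents

\section{Introduction}

Fix a bounded smooth domain $\Omega\subset\R^n$, write $M=\pa\Omega$, and let $a\in C^\infty(M)$. This paper concerns the problem
\begin{equation}\label{eq:u}
\left\{
\begin{aligned}
\Delta u&=0&&\text{in }\Omega\times(0,T^*),\\
\pa_tu^p&=-\pa_\nu u-au&&\text{on }M\times(0,T^*),
\end{aligned}
\right.
\end{equation}
with smooth positive initial data $u_0$ on $M$. It originates in boundary heat control \cite{DL,AC}. We identify a function on $M$ with its harmonic extension. With $\mathscr B$ the Dirichlet to Neumann map and $L=\mathscr B+a$, the problem becomes $\pa_tu^p=-Lu$. We assume throughout that the first eigenvalue of $L$ is positive. For $p>1$ solutions then vanish at a finite time $T^*$.

Jin, Xiong and Yang \cite{JXY} proved that for $1<p<\frac n{n-2}$ every solution is asymptotic to a separable one as $t\to T^*$. Their proof depends on the compactness of the subcritical trace embedding. We treat the critical case, and assume from now on that
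\[
p=\frac n{n-2},\qquad n\ge5 .
\]
The change of variables
\begin{equation}\label{eq:change}
u(x,t)=\Big(\frac2n(T^*-t)\Big)^{\frac{n-2}2}w(x,\tau),\qquad \tau=\frac n2\log\frac{T^*}{T^*-t}
\end{equation}
leads to
\begin{equation}\label{eq:w}
\pa_\tau w^p=w^p-Lw\quad\text{on }M\times(0,\infty).
\end{equation}
A \emph{steady state} is a solution $\varphi\ge0$ of $L\varphi=\varphi^p$. It is either zero, or smooth and positive \cite{Ch}. We call it \emph{nondegenerate} if $L-p\varphi^{p-1}$ is injective; in particular $\varphi=0$ is nondegenerate. For $\xi\in M$ and $\mu>0$ define the \emph{bubble} $B_{\xi,\mu}$ by
\[
B_{\xi,\mu}=L^{-1}\big(U_{\xi,\mu}^p\big),\qquad U_{\xi,\mu}(x)=\Big(\frac{(n-2)\mu}{\mu^2+|x-\xi|^2}\Big)^{\frac{n-2}2}.
\]
Let $H$ be the mean curvature of $M$, equal to $1$ on the unit sphere. The dynamics of the bubbles is governed by
\[
h=a-\frac{n-2}2H .
\]
When $h\equiv0$, \eqref{eq:u} is the boundary Yamabe flow, which converges by the work of Brendle \cite{B02} and Almaraz \cite{A15}. We consider instead the generic situation:
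\begin{itemize}
\item[(H1)] $\nabla h\neq0$ at every zero of $h$;
\item[(H2)] every steady state is nondegenerate.
\end{itemize}

\begin{thm}\label{thm:main}
Assume \emph{(H1)} and \emph{(H2)}, and let $u_0>0$ be smooth. Then there are a steady state $\varphi$, an integer $k\ge0$, and $C^1$ curves $(\xi_i(\tau),\mu_i(\tau))$, $1\le i\le k$, defined for large $\tau$, such that as $\tau\to\infty$
\begin{equation}\label{eq:resolution}
\left\|\frac{w(\cdot,\tau)}{\varphi+\sum_{i=1}^kB_{\xi_i(\tau),\mu_i(\tau)}}-1\right\|_{L^\infty(\Omega)}\to0,
\qquad \frac{\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2}{\mu_i\mu_j}\to\infty\quad(i\ne j).
\end{equation}
Moreover, for each $i$:
\begin{itemize}
\item[(i)] $\xi_i(\tau)$ converges to a point $\xi_i^*$ with $h(\xi_i^*)\ge0$, and
\[
|\xi_i(\tau)-\xi_i^*|\le C\tau^{-\frac{n-3}{2n}},\qquad \mu_i(\tau)\le C\tau^{-\frac{n-2}{2n}};
\]
\item[(ii)] $\displaystyle\limsup_{\tau\to\infty}\frac1{\tau\mu_i(\tau)}\le\frac{4h(\xi_i^*)}{(n-2)(n-3)}$. If $\xi_j^*\ne\xi_i^*$ for all $j\ne i$, then the limit exists and equality holds.
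\end{itemize}
\end{thm}

The next theorem gives the rates. Its hypothesis on the limit points is automatic when $h$ has no zeros. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

\begin{thm}\label{thm:laws}
In Theorem \ref{thm:main}, suppose that $k\ge1$ and $h(\xi_i^*)\neq0$ for all $i$. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] \emph{Separation.} The points $\xi_i^*$ are distinct, and $\tau\mu_i(\tau)\to\frac{(n-2)(n-3)}{4h(\xi_i^*)}$ for every $i$.
\item[(b)] \emph{Collision.} The points $\xi_i^*$ are not distinct, and at every large time there are $i\ne j$ with
\[
\mu_i\asymp\mu_j\asymp\max_l\mu_l\asymp\tau^{-\frac{n-2}n},\qquad |\xi_i-\xi_j|\asymp\tau^{-\frac{n-3}n}.
\]
\end{itemize}
\end{thm}

Both alternatives occur, and in both of them the bubbles can coexist with a positive steady state.

\begin{thm}\label{thm:exist}
Assume \emph{(H1)}, and let $\varphi$ be a nondegenerate steady state, possibly zero.
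\begin{itemize}
\item[(a)] Let $k\ge1$, and let $O_1,\dots,O_k$ be disjoint nonempty open subsets of $\{h>0\}$. Some solution satisfies the conclusions of Theorem \ref{thm:main} and Theorem \ref{thm:laws}(a) with this $\varphi$ and with $\xi_i^*\in O_i$.
\item[(b)] Let $O$ be a nonempty open subset of $\{h>0\}$. Some solution satisfies the conclusions of Theorem \ref{thm:main} and Theorem \ref{thm:laws}(b) with this $\varphi$, with $k=2$, and with $\xi_1^*=\xi_2^*\in O$.
\end{itemize}
\end{thm}

For example, bubbles can collide on the unit ball for every constant $a>\frac{n-2}2$. In the original variables the theorems give the following extinction rates.

\begin{cor}\label{cor:sup}
Assume \emph{(H1)} and \emph{(H2)}, and put $\Lambda(t)=\|u(\cdot,t)\|_{L^\infty}^{2/(n-2)}/(T^*-t)$. Every solution satisfies
\[
\limsup_{t\to T^*}\frac{\Lambda(t)}{|\log(T^*-t)|}\le\frac4{n-3}\max_Mh^+ .
\]
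In case (a) of Theorem \ref{thm:laws} the quotient tends to $\frac4{n-3}\max_ih(\xi_i^*)$. In case (b) with $k=2$ we have $\Lambda(t)\asymp|\log(T^*-t)|^{\frac{n-2}n}$.
\end{cor}

\begin{rem}
\emph{Conditions (H1) and (H2) hold for a residual set of $a\in C^\infty(M)$. Indeed, (H1) is open and dense by Sard's theorem. A positive function $\varphi$ is a steady state exactly when $a=\Psi(\varphi):=\varphi^{p-1}-\mathscr B\varphi/\varphi$. For $m>n$, $\Psi$ is a smooth Fredholm map of index zero from the positive functions in $H^{m+1}(M)$ to $H^m(M)$. Its regular values satisfy (H2), and they are dense by the Sard--Smale theorem. For each $j$, nondegeneracy of the steady states with $1/j\le\varphi\le j$ is an open condition in $H^m$. It is therefore open and dense in $C^\infty$.}
\end{rem}

We do not treat $n=3,4$, where the interaction of a bubble with $\varphi$ is at least as strong as the effect of $h$. When a limit point lies on $\{h=0\}$ we prove only the bounds of Theorem \ref{thm:main}, and not an exact rate.

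The classical counterpart of \eqref{eq:u} is the Sobolev critical fast diffusion equation with the Dirichlet condition. For that equation, Galaktionov--King \cite{GK} studied radial solutions, Sire--Wei--Zheng \cite{SWZ} constructed bubbling solutions, and Jin--Xiong \cite{JX24} classified the solutions below the energy of two bubbles. Jin--Xiong--Zhou \cite{JXZ} proved {\L}ojasiewicz--Simon inequalities near sums of bubbles for the corresponding functional; see \cite{MRS} for earlier inequalities of this kind. On closed manifolds, Kim--Musso \cite{KMu} constructed solutions of the Yamabe flow with a potential that bubble at distinct points, and Chen--Ma \cite{CM} characterized the potentials for which all solutions converge. For the energy critical heat equation, Kim--Merle \cite{KM} classified several multi-bubble regimes under the assumption that the bubbles do not collide. Clusters of bubbles are known for perturbed elliptic equations, for instance \cite{PV}. In contrast, Druet \cite{D} showed that, at bounded energy, blow-up for Yamabe type equations in high dimensions requires the potential to touch the geometric one. Theorem \ref{thm:exist}(b) shows that along the flow, clusters form where $h$ is strictly positive. We know of no earlier result that resolves all solutions of \eqref{eq:u} in the presence of bubbling, or that exhibits the collision law.

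The collision law has a simple heuristic explanation. Up to constants, two bubbles of scale $\mu$ at distance $D$ have excess energy $h\mu-(\mu/D)^{n-2}$. As a function of $\mu$, this has a ridge where $\mu^{n-3}\asymp D^{n-2}$. On the ridge the bubbles attract each other with $\dot D\asymp-\mu^3/D$, which gives the exponents in (b).

The proof rests on a gradient inequality, Proposition \ref{prop:grad}, that holds for all relative positions and sizes of the bubbles. It shows that the speed $\delta$ of the flow controls both $\mu_i^2$ and the excess energy to the power $\frac{n-1}{n-2}$. A center moves with speed at most $C\mu_i\delta$, and this turns out to be integrable in time. The inequality is obtained by grouping the bubbles according to the forces between them, rather than their distances. The collision rate is then derived by comparing the energy that is left with the distance that colliding bubbles must still travel. We use the expansions and the decomposition of Bahri \cite{Ba} and Bahri--Coron \cite{BC}, which were applied to curvature flows by Brendle \cite{B05} and Mayer \cite{Ma}. The decay of the curvature follows \cite{SS,B05,A15,JX23}. The pointwise estimate is in the spirit of \cite{DHR}.

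Section \ref{sec:bubbles} contains the estimates on bubbles, and Section \ref{sec:grad} the gradient inequality. Sections \ref{sec:extinction} and \ref{sec:uniform} establish the integral and the pointwise bounds. Theorems \ref{thm:main} and \ref{thm:laws} are proved in Section \ref{sec:convergence}, and Theorem \ref{thm:exist} in Section \ref{sec:exist}.

\section{Bubbles and some quantitative elliptic estimates}\label{sec:bubbles}

Unless indicated otherwise, integrals are over $M$, or over $\R^{n-1}$ for functions defined there. We write $X\ls Y$ for $X\le CY$. We put $\langle f,g\rangle=\int fLg$ and $\|g\|^2=\langle g,g\rangle$, and denote the dual norm by $\|\cdot\|_*$ and the $L^s$ norm by $\|\cdot\|_s$. By the trace inequality, $\|g\|_{p+1}\ls\|g\|$ and $\|g\|_*\ls\|g\|_{(p+1)/p}$. We also put
\[
q=\frac{p+1}2=\frac{n-1}{n-2},\qquad E(w)=\frac12\|w\|^2-\frac1{p+1}\int w^{p+1},\qquad E'(w)=Lw-w^p .
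\]

The operator $\mathscr B-\sqrt{-\Delta_M}$ is a classical pseudodifferential operator of order zero with principal symbol $\frac12\big(\mathrm{II}(\zeta,\zeta)/|\zeta|^2-(n-1)H\big)$; see \cite[Chapter 12, Appendix C]{T}. So $L-(1-\Delta_M)^{1/2}$ has order zero, and its principal symbol $b_x(\zeta)$ is even in $\zeta$ and has mean $h(x)$ over $|\zeta|=1$. Let $G$ denote both $L^{-1}$ and its kernel. The standard expansion of pseudodifferential kernels gives, for small $X,Y\in T_\xi M\cong\R^{n-1}$,
\begin{equation}\label{eq:G}
G(\exp_\xi X,\exp_\xi Y)=G_0(X-Y)+G_1^\xi(X-Y)+O\big((|X|+|Y|)^2|X-Y|^{2-n}\big).
\end{equation}
Here $G_0$ and $G_1^\xi$ are the even homogeneous kernels of the multipliers $|\zeta|^{-1}$ and $-b_\xi(\zeta)|\zeta|^{-2}$. The remainder obeys the same bound after applying $\nabla_\xi$ (in a smooth local frame) or $X\cdot\nabla_X+Y\cdot\nabla_Y$. Also $|\nabla^mG|\ls|x-y|^{2-n-m}$. The maximum principle and Hopf's lemma give $G>0$, and hence $G\asymp|x-y|^{2-n}$.

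The function $\bU(y)=\big(\frac{n-2}{1+|y|^2}\big)^{\frac{n-2}2}$ solves $(-\Delta)^{1/2}\bU=\bU^p$ on $\R^{n-1}$. The letter $\pa$ will stand for a \emph{normalized derivative} in the parameters: either the scale derivative $\mu\pa_\mu$, or a translation derivative $\mu\,e\cdot\nabla_\xi$ with $e\in T_\xi M$, $|e|=1$. We write $\pa\bU$ for the corresponding derivative of the flat bubble at $(\xi,\mu)=(0,1)$. It is even in the first case and odd in the second. We need the constants
\begin{equation}\label{eq:const}
\begin{gathered}
S=\frac1{2(n-1)}\int\bU^{p+1},\qquad c_0=p\int\bU^{p-1}(\mu\pa_\mu\bU)^2=\frac{n-2}4\int\bU^{p+1},\\
c_1=\frac12\int\bU^2=\frac1{n-3}\int\bU^{p+1}.
\end{gathered}
\end{equation}
To view a function $g$ \emph{in the frame of} $(\xi,\mu)$ means to consider $y\mapsto\mu^{\frac{n-2}2}g(\exp_\xi\mu y)$.

\begin{lem}\label{lem:bubble}
Let $U=U_{\xi,\mu}$, $B=B_{\xi,\mu}$ and $\rho=(\mu^2+|x-\xi|^2)^{1/2}$, with $\mu$ small.
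\begin{itemize}
\item[(i)] We have $B\asymp U$, and
\begin{gather*}
|\pa B|+|\pa\pa'B|\ls U,\qquad |\nabla B|+|\nabla_\xi B|\ls U/\rho,\\
|B-U|+|\pa(B-U)|\ls\rho U,\qquad |\nabla(B-U)|\ls\rho^{-1/2}U .
\end{gather*}
\item[(ii)] In the frame of $(\xi,\mu)$, locally uniformly as $\mu\to0$,
\[
(B-U)/\mu=G_1^\xi*\bU^p+o(1),\qquad \pa(B-U)/\mu=G_1^\xi*\pa(\bU^p)+o(1).
\]
\item[(iii)] $E(B)=S+c_1h(\xi)\mu+O(\mu^2)$, and the remainder is still $O(\mu^2)$ after applying $\mu\pa_\mu$ or $\nabla_\xi$.
\end{itemize}
\end{lem}

\begin{proof}
In normal coordinates the area element is $1+O(|Y|^2)$, and $|\exp_\xi Y-\xi|=|Y|(1+O(|Y|^2))$. Insert \eqref{eq:G} in $B=G(U^p)$. Since $\int(|X|+|Y|)^2|X-Y|^{2-n}U^p\,\ud Y\ls\rho^2U$, we obtain at $x=\exp_\xi\mu y$
\begin{equation}\label{eq:Bexp}
B=U+\mu^{\frac{4-n}2}(G_1^\xi*\bU^p)(y)+O(\rho^2U),\qquad |G_1^\xi*\bU^p|\ls(1+|y|)^{3-n}.
\end{equation}
The same computation applies to $\pa B=G(\pa(U^p))$. Together with $G\asymp|x-y|^{2-n}$ and $|\pa U|+|\pa\pa'U|\ls U$, this proves (ii) and the bounds in (i) that do not involve $\nabla$ or $\nabla_\xi$.

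Next, split $G(U^p)(x)$ with a cutoff at distance $\rho(x)/4$ from $x$. Let derivatives fall on $U^p$ in the near part and on $G$ in the far part. This gives $|\nabla^mB|\ls\rho^{-m}U$ for $m\le2$, and the bound on $\nabla(B-U)$ follows by interpolation. If $e^\top$ is the tangential part of the constant vector field $e\in T_\xi M$, then
\begin{equation}\label{eq:transl}
e\cdot\nabla_\xi U^p=-e^\top\cdot\nabla U^p+O(U^p).
\end{equation}
The commutator of $G$ with $e^\top\cdot\nabla$ has order $-1$. Hence $e\cdot\nabla_\xi B=-e^\top\cdot\nabla B+O(U)$, which completes (i).

Finally,
\[
E(B)=\int\Big(\frac12U^pB-\frac{B^{p+1}}{p+1}\Big)=\frac1{2(n-1)}\int U^{p+1}-\frac12\int U^p(B-U)+O\Big(\int\rho^2U^{p+1}\Big).
\]
The last integral is $O(\mu^2)$. By Plancherel's theorem, $\int\bU^p\,(G_1^\xi*\bU^p)=-h(\xi)\int\bU^2$. So \eqref{eq:Bexp} gives the expansion in (iii). Written in the variable $y$, each remainder above keeps its bound when $\mu\pa_\mu$ or $\nabla_\xi$ is applied at fixed $y$, because this is true in \eqref{eq:G}.
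\end{proof}

Now fix a nondegenerate steady state $\varphi$ and an integer $k\ge0$. For $z=(\xi_i,\mu_i)_{i=1}^k$ we use the notation $U_i,B_i,\rho_i$ and $h_i=h(\xi_i)$. If $\varphi>0$ we add an index $0$, with $U_0=B_0=\varphi$ and $\mu_0=\rho_0=D_{0j}=1$. For $i\ne j$ put
\[
D_{ij}^2=\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2\ \ (i,j\ge1),\qquad \va_{ij}=\Big(\frac{\mu_i\mu_j}{D_{ij}^2}\Big)^{\frac{n-2}2},\qquad I_{ij}=\int U_i^pB_j=I_{ji}.
\]
We also set
\[
W=W_z=\sum_jB_j,\qquad \mu=\max_{i\ge1}\mu_i,\qquad \va=\max_{i\ne j}\va_{ij},\qquad e_i=\sum_{j\ne i}\va_{ij},
\]
where an empty maximum is zero. In this section and the next, $\mu+\va$ is small, and $o(1)$ tends to zero with it. Fix $s\in(q^2/p,q)$; note that $q^2/p>1$. Put $\gamma=sp/(2q)$, so that $q<2\gamma<2$.

\begin{lem}\label{lem:int}
For distinct indices $i,j,l$, we have $I_{ij}\asymp\int U_i^pU_j\asymp\va_{ij}$, and
\begin{gather}
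\int(U_iU_j)^q\ls\va_{ij}^s,\qquad \big\|(U_iU_j)^{p/2}\big\|_{(p+1)/p}\ls\va_{ij}^\gamma,\label{eq:i1}\\
\int\rho_iU_i^pU_j\ls\mu_i|\log\mu_i|\,\va_{ij}\ \ (i\ge1),\qquad
\int U_j^pU_i\min\{1,U_l/U_j\}\ls\va_{ij}\va_{jl}^{1-1/s},\label{eq:i2}\\
\int U_i^pU_j/\rho_j\ls\va_{ij}/D_{ij}\quad\text{if }\mu_i\le\mu_j.\label{eq:i3}
\end{gather}
\end{lem}

\begin{proof}
We have $U_i\asymp\mu_i^{\frac{n-2}2}\rho_i^{2-n}$. On $\{\rho_i\le\rho_j\}$ we have $\rho_j\gtrsim D_{ij}+\rho_i$, and symmetrically on the complement. Integrating over these two sets gives \eqref{eq:i3}, the first bound in \eqref{eq:i2}, and
\[
\int U_i^{p+1-\sigma}U_j^\sigma\ls\va_{ij}^\sigma\qquad\text{for }\sigma=1\text{ and }\sigma=s .
\]
The lower bound for $\int U_i^pU_j$ comes from the set $\{\rho_i\le2\mu_i\}$. Since $(U_iU_j)^q\le U_i^{p+1-s}U_j^s+U_j^{p+1-s}U_i^s$, \eqref{eq:i1} follows. By H\"older's inequality for the measure $U_j^{p+1}\ud S$, the second integral in \eqref{eq:i2} is at most $(\int U_j^{p+1-s}U_i^s)^{1/s}(\int U_j^pU_l)^{1-1/s}$.
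\end{proof}

\begin{lem}\label{lem:force}
Let $i\ge1$ and $j\ne i$. Then $|\mu_i\pa_{\mu_i}I_{ij}|\ls\va_{ij}$ and $|\nabla_{\xi_i}I_{ij}|\ls\va_{ij}/D_{ij}$. Moreover:
\begin{itemize}
\item[(i)] if $\mu_i/D_{ij}\to0$, then $\mu_i\pa_{\mu_i}I_{ij}=(\frac{n-2}2+o(1))I_{ij}$;
\item[(ii)] if in addition $\mu_i\asymp\mu_j$ and $D_{ij}\to0$, then, as vectors in $\R^n$,
\[
\nabla_{\xi_i}I_{ij}=-(n-2)I_{ij}\frac{\xi_i-\xi_j}{D_{ij}^2}+o(\va_{ij}/D_{ij}).
\]
\end{itemize}
\end{lem}

\begin{proof}
The first bound is clear. By \eqref{eq:transl} and an integration by parts,
\begin{equation}\label{eq:dI}
e\cdot\nabla_{\xi_i}I_{ij}=\int U_i^p\,e^\top\cdot\nabla B_j+O(\va_{ij}).
\end{equation}
If $\mu_i\le\mu_j$, the second bound follows from \eqref{eq:i3}. Otherwise apply \eqref{eq:i3} to $\nabla_{\xi_i}I_{ij}=\int U_j^p\nabla_{\xi_i}B_i$.

Fix a small $\theta>0$. The set $\{\rho_i\ge\theta D_{ij}\}$ contributes $O_\theta(\va_{ij}\mu_i/D_{ij})$ to $I_{ij}$ and to $\mu_i\pa_{\mu_i}I_{ij}$. On its complement, $B_j=(1+O(\theta))B_j(\xi_i)$. Since the integral of the $p$-th power of a flat bubble is a multiple of $\mu^{\frac{n-2}2}$, we obtain (i). In case (ii), the same set contributes
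\[
O_\theta\big(\va_{ij}\mu_iD_{ij}^{-2}\log(D_{ij}/\mu_j)\big)=o(\va_{ij}/D_{ij})
\]
to \eqref{eq:dI}. On its complement, Lemma \ref{lem:bubble}(i) gives
\[
\nabla B_j=-(n-2)B_j\frac{\xi_i-\xi_j}{D_{ij}^2}+(O(\theta)+o(1))\frac{B_j}{D_{ij}} .
\]
Letting $\theta\to0$ proves (ii).
\end{proof}

\section{A gradient inequality near sums of bubbles}\label{sec:grad}

Put $E_*=E(\varphi)+kS$. The size of the largest force on a center is measured by
\[
N=\mu^2+\max_{1\le i\ne j\le k}\va_{ij}\frac{\mu_i}{D_{ij}} .
\]
We have $\va_{ij}^q=\va_{ij}\sqrt{\mu_i\mu_j}/D_{ij}$, and $\va_{0j}^q=\mu_j^{(n-1)/2}\le\mu^2$ because $n\ge5$. Therefore
\begin{equation}\label{eq:epsN}
\va^q\le N,\qquad \va^{2\gamma}=o(N).
\end{equation}

\begin{lem}\label{lem:W}
We have $\|E'(W)\|_{(p+1)/p}\ls\mu+\va^\gamma$, and
\begin{gather}
E(W)=E_*+c_1\sum_{i\ge1}h_i\mu_i-\sum_{i<j}I_{ij}+O(\mu^2)+o(\va),\label{eq:EW}\\
\int E'(W)\,\pa B_i=\pa E(B_i)-\sum_{j\ne i}\pa I_{ij}+
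\begin{cases}o(e_i)&\text{for }\pa=\mu_i\pa_{\mu_i},\\ o(N)&\text{for }\pa=\mu_i\,e\cdot\nabla_{\xi_i}.\end{cases}\label{eq:dEW}
\end{gather}
\end{lem}

\begin{proof}
We have $E'(W)=\sum_jU_j^p-W^p$. Since $1<p<2$, and by Lemma \ref{lem:bubble},
\begin{equation}\label{eq:res}
\Big|W^p-\sum_jB_j^p\Big|\ls\sum_{j\ne l}(U_jU_l)^{p/2},\qquad |B_j^p-U_j^p|+|\pa(B_j^p-U_j^p)|\ls\rho_jU_j^p .
\end{equation}
For $j\ge1$ we have $\|\rho_jU_j^p\|_{(p+1)/p}\ls\mu_j$, while $B_0=U_0$. This proves the first claim. The expansion \eqref{eq:EW} follows from Lemmas \ref{lem:bubble} and \ref{lem:int} and the inequality
\[
\Big|W^{p+1}-\sum_jB_j^{p+1}-(p+1)\sum_{j\ne l}B_j^pB_l\Big|\ls\sum_{j\ne l}(U_jU_l)^q .
\]

Let $\Theta=W^p-\sum_jB_j^p-pB_i^{p-1}\sum_{j\ne i}B_j$. The error in \eqref{eq:dEW} equals
\[
\sum_{j\ne i}\int\big[(U_j^p-B_j^p)\pa B_i+B_j\,\pa(U_i^p-B_i^p)\big]-\int\Theta\,\pa B_i .
\]
By \eqref{eq:i2} the sum is $O(\mu|\log\mu|e_i)$. This is $o(e_i)$, and by \eqref{eq:epsN} it is also $o(N)$. At each point, expand $W^p$ around the largest of the $B_j$. This gives
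\[
|\Theta|U_i\ls\sum_{j\ne i}m_{ij}\Big((U_iU_j)^q+\sum_{l\ne i,j}U_j^pU_i\min\{1,U_l/U_j\}\Big),\qquad m_{ij}=\min\big\{1,(U_j/U_i)^{\frac1{n-2}}\big\}.
\]
By Lemma \ref{lem:int}, the large bracket has integral $o(\va_{ij})$. This settles the scale derivative. For a translation derivative, $|\pa B_i|\ls U_i\mu_i/\rho_i$, and
\[
m_{ij}\frac{\mu_i}{\rho_i}\asymp\min\Big\{\frac{\mu_i}{\rho_i},\frac{\sqrt{\mu_i\mu_j}}{\rho_j}\Big\}\ls\frac{\mu_i+\sqrt{\mu_i\mu_j}}{D_{ij}}\ls\frac N{\va_{ij}} .
\]
Hence $\int|\Theta\,\pa B_i|=o(N)$.
\end{proof}

Let $\Pi(g)=\sum|\int W^{p-1}g\,\pa B_i|$, summed over $i\ge1$ and over the scale derivative and $n-1$ orthogonal translation derivatives of $B_i$. The \emph{unstable directions} $\psi_1,\psi_2,\dots$ are $B_1,\dots,B_k$, followed, if $\varphi>0$, by an orthonormal basis of eigenfunctions of $L\psi=\lambda\varphi^{p-1}\psi$ with $\lambda<p$.

\begin{lem}\label{lem:linear}
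For all $g\in H^{1/2}(M)$,
\begin{gather}
\|g\|\ls\|Lg-pW^{p-1}g\|_*+\Pi(g),\label{eq:inv}\\
\|g\|^2-p\int W^{p-1}g^2\ge c\|g\|^2-C\Pi(g)^2-C\sum_l\langle g,\psi_l\rangle^2 .\label{eq:coer}
\end{gather}
\end{lem}

\begin{proof}
The problem $(-\Delta)^{1/2}g=\lambda\bU^{p-1}g$ is conformal to the Steklov problem on the ball, so its eigenvalues are $1+\frac{2l}{n-2}$, $l\ge0$. The first eigenspace is spanned by $\bU$. The second, with $\lambda=p$, is spanned by the $\pa\bU$.

Suppose that one of the estimates fails along a sequence with $\mu+\va\to0$ and $\|g\|=1$. Then $\Pi(g)\to0$. Let $g_0$ be a weak limit of $g$, and let $g_j\in\dot H^{1/2}(\R^{n-1})$ be weak limits in the frames of $(\xi_j,\mu_j)$. Then $g_j$ is orthogonal to all $\pa\bU$. Since $\va\to0$, the frames are asymptotically orthogonal, so $\sum_{j\ge0}\|g_j\|^2\le1$. From $W^{p-1}\le\sum_jB_j^{p-1}$, $\bU^{p-1}\in L^{n-1}$ and local compactness, we get
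\[
\limsup\int W^{p-1}g^2\le\int\varphi^{p-1}g_0^2+\sum_{j\ge1}\int\bU^{p-1}g_j^2 .
\]
If \eqref{eq:inv} fails, each limit solves its linearized equation and hence vanishes. If \eqref{eq:coer} fails, each limit is orthogonal to all eigenfunctions with $\lambda\le p$. In both cases $\limsup p\int W^{p-1}g^2<1$, which contradicts the failure of the estimate.
\end{proof}

For a smooth function $w>0$ on $M$ define
\[
\dd(w)=\inf_z\big(\|w-W_z\|_{p+1}+\mu+\va\big),\qquad \delta^2=\int E'(w)^2w^{1-p},\qquad F=E(w)-E_* .
\]
From now on $\dd(w)$ is small. H\"older's inequality gives $\|E'(w)\|_{(p+1)/p}\ls\delta$. We choose the parameters $z=z(w)$ by the conditions
\begin{equation}\label{eq:orth}
\int(w^p-W^p)\,\pa B_i=0\quad\text{for all }i\ge1\text{ and all }\pa .
\end{equation}
These say that $z$ is a critical point of $z\mapsto\int(\frac1{p+1}W_z^{p+1}-w^pW_z)$. In the metric $\sum_i\mu_i^{-2}(\ud\mu_i^2+|\ud\xi_i|^2)$, the Hessian of this function is
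\begin{equation}\label{eq:gram}
p\int W^{p-1}\pa W\pa'W-\int(w^p-W^p)\,\pa\pa'W .
\end{equation}
It is uniformly positive on a ball of fixed radius around any parameter that nearly realizes $\dd(w)$. So \eqref{eq:orth} has exactly one solution in that ball. This solution is a $C^1$ function of $w$, and $v=w-W$ satisfies $\|v\|_{p+1}+\mu+\va\ls\dd(w)$. If $W_z$ and $W_{z'}$ are close, then $z'$ is close to a reordering of $z$, as one sees by taking weak limits in each frame. Thus $z(w)$ is well defined up to the order of the bubbles.

Let $Q=w^p-W^p-pW^{p-1}v$, so that $|Q|\ls\min\{|v|^p,W^{p-2}v^2\}$. Then
\begin{equation}\label{eq:v}
Lv-pW^{p-1}v=E'(w)-E'(W)+Q ,
\end{equation}
and \eqref{eq:orth} gives $\Pi(v)\ls\|v\|_{p+1}^p$. Lemmas \ref{lem:W} and \ref{lem:linear} and Taylor's formula yield
\begin{equation}\label{eq:F}
\|v\|\ls\delta+\mu+\va^\gamma,\qquad F=c_1\sum_{i\ge1}h_i\mu_i-\sum_{i<j}I_{ij}+O(\delta^2+\mu^2)+o(\va).
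\end{equation}
Testing \eqref{eq:v} with $\pa B_i$ gives
\begin{equation}\label{eq:R}
\int E'(w)\,\pa B_i=\int E'(W)\,\pa B_i+R_1+R_2+R_3,
\end{equation}
where
\[
R_1=\int v\,\pa(U_i^p-B_i^p),\qquad R_2=-p\int v(W^{p-1}-B_i^{p-1})\pa B_i,\qquad R_3=-\int Q\,\pa B_i .
\]
The left side of \eqref{eq:R} is $O(\delta)$. Since $(W^{p-1}-B_i^{p-1})U_i\ls\sum_{j\ne i}(U_iU_j)^{p/2}$, we have
\begin{equation}\label{eq:Rb}
|R_1|\ls\mu_i\|v\|,\qquad|R_2|\ls\va^\gamma\|v\|,\qquad|R_3|\ls\int U_i^{p-1}v^2\ls\|v\|^2 .
\end{equation}

\begin{prop}\label{prop:grad}
Assume \emph{(H1)}. If $\dd(w)$ is small enough, then
\[
N+\dd(w)^2+\max_i(|h_i|\mu_i)^q+\min\{|F|,1\}^q\ls\delta .
\]
\end{prop}

\begin{proof}
We may assume $\delta\le1$. It is enough to show that $N\ls\delta$. Indeed, \eqref{eq:dEW} and \eqref{eq:R} for the scale derivative then give $|h_i|\mu_i\ls\va+\delta\ls\delta^{1/q}$, and the remaining bounds follow from \eqref{eq:epsN} and \eqref{eq:F}.

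Suppose that $\dd(w)\to0$ and $\delta=o(N)$ along a sequence. After passing to a subsequence, the centers converge, and all ratios that appear below have limits in $[0,\infty]$.

\emph{Step 1. The balance equations.} We claim that for $1\le i\le k$,
\begin{align}
c_1h_i\mu_i-\sum_{j\ne i}\mu_i\pa_{\mu_i}I_{ij}&=O(\mu_i^2)+o(e_i+N),\label{eq:S}\\
c_1\mu_i\nabla h(\xi_i)-\sum_{j\ne i}\nabla_{\xi_i}I_{ij}&=o(N/\mu_i).\label{eq:T}
\end{align}
By \eqref{eq:epsN} and \eqref{eq:F}, $\|v\|\ls N^{1/2}$ and $R_2=o(N)$. Let $\beta=\lim\mu_i/N^{1/2}$ and $\xi=\lim\xi_i$. Let $\hat v$ be a weak limit of $v/N^{1/2}$ in the frame of $(\xi_i,\mu_i)$. In \eqref{eq:v}, the right side is $\sum_j(B_j^p-U_j^p)$ up to a term of norm $o(N^{1/2})$, and only $j=i$ contributes to the limit in this frame. By Lemma \ref{lem:bubble}(ii) and \eqref{eq:orth},
\[
(-\Delta)^{1/2}\hat v-p\bU^{p-1}\hat v=\beta p\,\bU^{p-1}\,(G_1^\xi*\bU^p),\qquad\int\bU^{p-1}\hat v\,\pa\bU=0\quad\text{for all }\pa .
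\]
This problem has at most one solution, and its right side is even. So $\hat v$ is even, and $\hat v=0$ if $\beta=0$. The convergence to $\hat v$ is strong in $L^2(\bU^{p-1}\ud y)$, so $R_3/N\to-\frac{p(p-1)}2\int\bU^{p-2}\hat v^2\,\pa\bU$. By Lemma \ref{lem:bubble}(ii) and \eqref{eq:res}, $R_1/N$ tends to $\beta$ times the integral of $\hat v$ against a function with the parity of $\pa\bU$. Both limits vanish for a translation derivative. For the scale derivative they vanish if $\beta=0$, and otherwise $R_1+R_3=O(N)=O(\mu_i^2)$. The claim now follows from \eqref{eq:R}, \eqref{eq:dEW} and Lemma \ref{lem:bubble}(iii).

\emph{Step 2. Consequences of the scale equation.} We claim that
\begin{equation}\label{eq:eh}
|h_i|\mu_i\ls e_i+\mu_i^2+o(N),\qquad e_i\ls|h_i|\mu_i+\mu_i^2+o(N).
\end{equation}
The first bound is immediate from \eqref{eq:S}. For the second, write $j\prec i$ if $\mu_i/D_{ij}\not\to0$. In that case $j\ge1$, $\mu_j=o(\mu_i)$ and $|\xi_i-\xi_j|\ls\mu_i$. For all other $j$ we have $\mu_i\pa_{\mu_i}I_{ij}\gtrsim\va_{ij}$, by Lemma \ref{lem:force}(i). So \eqref{eq:S} gives
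\[
e_i\ls|h_i|\mu_i+\mu_i^2+o(N)+\sum_{j\prec i}e_j .
\]
Since $|h_j|\le|h_i|+C\mu_i$ for $j\prec i$, the claim follows by induction in the order of increasing scale.

\emph{Step 3. Strong pairs.} Call a pair $\{i,j\}\subset\{1,\dots,k\}$ \emph{strong} if $\va_{ij}(\mu_i+\mu_j)/D_{ij}\gtrsim N$. We claim that then $\mu_i\asymp\mu_j$. Suppose that $\mu_j=o(\mu_i)$. Then
\[
\va_{ij}\gtrsim ND_{ij}/\mu_i\ge\max\{N,\mu_iD_{ij}\}.
\]
Since $\mu_j^2=o(N)$, the second bound in \eqref{eq:eh} for the index $j$ gives $\va_{ij}\ls|h_j|\mu_j$. It follows that $D_{ij}=o(|h_j|)$, and so $|h_i|\asymp|h_j|$. Thus $|h_i|\mu_i\gtrsim\va_{ij}\mu_i/\mu_j$, which is much larger than $N$. The first bound in \eqref{eq:eh} now gives $e_i\gtrsim\va_{ij}\mu_i/\mu_j$. By \eqref{eq:epsN},
\[
N\gtrsim e_i^q\gtrsim\va_{ij}^q\Big(\frac{\mu_i}{\mu_j}\Big)^q=\va_{ij}\frac{\mu_i}{D_{ij}}\Big(\frac{\mu_i}{\mu_j}\Big)^{q-\frac12}\gtrsim N\Big(\frac{\mu_i}{\mu_j}\Big)^{q-\frac12},
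\]
which is impossible. This proves the claim. Consequently, every strong pair satisfies
\[
\va_{ij}\asymp N^{1/q},\qquad \mu_i/D_{ij}\asymp N^{\frac1{n-1}}\to0,\qquad D_{ij}\ls\mu^{1-\frac2{n-1}}\to0 .
\]

\emph{Step 4. The translation equation.} Let $J$ be a connected component, possibly a single index, of the graph whose edges are the strong pairs. All its scales are comparable to one number $m$, and its centers lie within distance $CmN^{-1/(n-1)}$ of each other. By Lemma \ref{lem:force}, an index $j$ for which $\{i,j\}$ is not strong contributes $o(N/\mu_i)$ to \eqref{eq:T}. This includes $j=0$, since $\mu_i\va_{i0}=\mu_i^{n/2}$. Hence, for $i\in J$,
\begin{equation}\label{eq:TJ}
c_1\mu_i\nabla h(\xi_i)+(n-2)\sum_{j:\,\{i,j\}\text{ strong}}I_{ij}\frac{\xi_i-\xi_j}{D_{ij}^2}=o(N/m).
\end{equation}

Suppose first that $\mu^2=o(N)$. Then there is a strong pair, and we take $J$ to contain it. The first term in \eqref{eq:TJ} is $o(N/m)$. Fix $i_0\in J$, take the inner product of \eqref{eq:TJ} with $\xi_i-\xi_{i_0}$, and sum over $i\in J$. We obtain
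\[
N^{1/q}\ls\sum_{\{i,j\}\subset J\text{ strong}}I_{ij}\frac{|\xi_i-\xi_j|^2}{D_{ij}^2}=o\big(N^{1-\frac1{n-1}}\big)=o(N^{1/q}),
\]
a contradiction.

Otherwise $N\asymp\mu^2$, and we take $J$ to contain a bubble of scale $\mu$. Its centers converge to a single point $\xi$. By \eqref{eq:eh} and \eqref{eq:epsN}, $|h_i|\mu_i\ls\mu^{2/q}=o(\mu)$, so $h(\xi)=0$. When \eqref{eq:TJ} is summed over $J$ the interactions cancel, and we obtain $\nabla h(\xi)=0$. This contradicts (H1).
\end{proof}

Where $h$ is positive, the gradient can be much smaller than $\mu$ only when two bubbles support each other.

\begin{prop}\label{prop:bal}
Assume \emph{(H1)}, and let $k\ge1$ and $h_0>0$. There is $\eta>0$ with the following property. If $\dd(w)\le\eta$, if $h_i\ge h_0$ for all $i$, and if $\delta\le\eta\mu$, then $F\asymp\mu$, and there are $1\le i<j\le k$ with $\mu_i\asymp\mu_j\asymp\va_{ij}\asymp\mu$.
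\end{prop}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence with $\dd(w)\to0$ and $\delta=o(\mu)$. By Proposition \ref{prop:grad}, $N=o(\mu)$. So \eqref{eq:R} and \eqref{eq:Rb} give \eqref{eq:S} with right side $o(e_i+\mu)$. Step 2 above then gives $e_i\ls\mu_i+o(\mu)$. Also $\va_{i0}=o(\mu)$, since $n\ge5$. Hence each pair either has $\va_{ij}=o(\mu)$, or has $i,j\ge1$ and $\mu_i\asymp\mu_j\asymp\va_{ij}\asymp\mu$. In the second case Lemma \ref{lem:force}(i) applies to both indices. Summing \eqref{eq:S} over $i$, we find
\[
c_1\sum_ih_i\mu_i=(n-2)\sum_{i<j}I_{ij}+o(\mu).
\]
So a pair of the second kind exists, and \eqref{eq:F} gives $F=\frac{n-3}{n-2}c_1\sum_ih_i\mu_i+o(\mu)$.
\end{proof}

\section{Extinction in finite time, and integral bounds}\label{sec:extinction}

The following facts from \cite{JXY} hold for every $p>1$: short time existence and the comparison principle (Theorem 3.2 and Proposition 3.3); the lower bounds $u^{-p}Lu\ge-C$ and, for bounded solutions, $\min u\ge c\int u^{p+1}$ (Proposition 4.3 and its proof); and the bounds on all derivatives of a solution that lies between two positive constants (the proof of Theorem 6.1).

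\begin{lem}\label{lem:ext}
The maximal time $T^*$ is finite, and $\|u(\cdot,t)\|_{p+1}\asymp(T^*-t)^{\frac{n-2}2}$. The function $w$ in \eqref{eq:change} satisfies $\|w\|\asymp\|w\|_{p+1}\asymp1$, and $K:=w^{-p}Lw\ge-C$.
\end{lem}

\begin{proof}
We repeat the argument of \cite[Proposition 4.6]{JXY}. Multiples of the first eigenfunction of $L$ are supersolutions, so $u$ is bounded. By the facts above, $u$ can be continued as long as $Z=\|u\|_{p+1}^{p-1}$ stays away from zero. We have $Z'=-\frac{p-1}p\|u\|^2/\|u\|_{p+1}^2$. This quotient is nonincreasing by the Cauchy--Schwarz inequality, and bounded below by the trace inequality. Hence $T^*<\infty$ and $Z\asymp T^*-t$. Finally, $K=\frac2n(T^*-t)u^{-p}Lu$.
\end{proof}

Put $f=1-K=p\,\pa_\tau w/w$ and $\ud\omega=w^{p+1}\ud S$. Then $\delta^2=\int f^2\ud\omega$ and
\begin{equation}\label{eq:diss}
\frac{\ud}{\ud\tau}E(w)=-\frac{\delta^2}p .
\end{equation}

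\begin{prop}\label{prop:K}
As $\tau\to\infty$, $\|K-1\|_\infty\to0$. In particular $\delta\to0$.
\end{prop}

\begin{proof}
Extend $f$ to $\Omega$ by $f=p\,\pa_\tau w/w$. Then $\operatorname{div}(w^2\nabla f)=0$ in $\Omega$, and on $M$
\[
\pa_\tau f=-\frac1pw^{1-p}\pa_\nu f+\frac2nKf,\qquad\pa_\tau\,\ud\omega=\frac{2(n-1)}nf\,\ud\omega .
\]
Let $\sigma=n-\frac12$. Integrating by parts, dropping the gradient term, and using $K\ge-C$, we get
\[
\frac{\ud}{\ud\tau}\int\Big(K_+^{\sigma-1}-\frac1{2(n-1)}\Big)\ud\omega\le-\frac1n\int(K_+^{\sigma-1}-1)(K-1)\,\ud\omega\le-c\int|f|^\sigma\ud\omega .
\]
So $y=\int|f|^\sigma\ud\omega$ is integrable in time. The trace inequality for $gw$ reads
\[
c\|g\|_{L^{2q}(\ud\omega)}^2\le\int_\Omega w^2|\nabla g|^2\,\ud x+\int Kg^2\,\ud\omega .
\]
For $m\ge\sigma$ and $g=|f|^{m/2}$, it follows that
\[
\frac{\ud}{\ud\tau}\int g^2\ud\omega+c\|g\|_{L^{2q}(\ud\omega)}^2\le Cm\int(1+|f|)g^2\ud\omega .
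\]
By H\"older's inequality, $\int|f|g^2\ud\omega\le y^{1/\sigma}\|g\|_{L^{2q}(\ud\omega)}^{2\theta}\|g\|_{L^2(\ud\omega)}^{2-2\theta}$, where $\theta=\frac{n-1}\sigma<1$. Young's inequality then gives
\begin{equation}\label{eq:moser}
\frac{\ud}{\ud\tau}\int g^2\ud\omega+\frac c2\|g\|_{L^{2q}(\ud\omega)}^2\le Cm^{2\sigma}(1+y^2)\int g^2\ud\omega .
\end{equation}
For $m=\sigma$ this says $(\arctan y)'\le Cy$. Since $y$ is integrable, $y\to0$. Moser's iteration of \eqref{eq:moser} now gives $\|f(\tau)\|_\infty\ls\sup_{[\tau-1,\tau]}y^{1/\sigma}\to0$.
\end{proof}

\section{Uniform upper and lower bounds}\label{sec:uniform}

We use Almaraz's version \cite[Theorem 1.3]{A14} of Struwe's compactness theorem. In our notation it states the following. Let $w_\nu\ge0$ be bounded in $H^{1/2}(M)$, with $\|E'(w_\nu)\|_*\to0$. Then along a subsequence there are a steady state $\varphi$, an integer $k\ge0$ and parameters $z_\nu$ with $\mu+\va\to0$, such that $\|w_\nu-W_{z_\nu}\|_{p+1}\to0$ and $E(w_\nu)\to E(\varphi)+kS$. (The truncated bubbles used there differ from ours by $o(1)$ in $L^{p+1}$, by Lemma \ref{lem:bubble}.)

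\begin{prop}\label{prop:tube}
Assume \emph{(H1)} and \emph{(H2)}. There are a steady state $\varphi$ and an integer $k\ge0$ for which $\dd(w(\tau))\to0$ as $\tau\to\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:ext} and Proposition \ref{prop:K}, the compactness theorem applies to $w(\tau_\nu)$ whenever $\tau_\nu\to\infty$. So the set of $L^2$ limit points of $w(\tau)$ is connected, is bounded in $H^{1/2}$, and consists of steady states. Suppose that positive members $\varphi_\nu$ of this set converge in $L^2$ to $\varphi$. By the compactness theorem, along a subsequence $\dd(\varphi_\nu)\to0$ with respect to $\varphi$ and some number of bubbles. But $\delta=0$ for $\varphi_\nu$. By Proposition \ref{prop:grad} there are no bubbles, and $\varphi_\nu=\varphi$. The set is therefore discrete, so it is a single point $\varphi$. The integer $k$ is determined by $\lim E(w(\tau))=E(\varphi)+kS$.
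\end{proof}

From here to the end of Section \ref{sec:convergence}, we use only that (H1) holds, that $\varphi$ is nondegenerate, and that $\dd(w(\tau))\to0$. For large $\tau$, \eqref{eq:orth} defines a $C^1$ curve $z(\tau)$ along which $\mu+\va\to0$.

\begin{prop}\label{prop:rel}
As $\tau\to\infty$, $\|w/W-1\|_{L^\infty(\Omega)}\to0$.
\end{prop}

\begin{proof}
By the maximum principle it suffices to work on $M$. We have $v=G(Kw^p-\sum_jU_j^p)$ and $G(W^p)\ls W$. In \eqref{eq:i2}, divide by the factor $\mu^{(n-2)/2}$ of the bubble that appears to the first power, and let its scale tend to zero. This gives
\[
G(\rho_jU_j^p)=o(U_j)\quad(j\ge1),\qquad G\big(U_j^p\min\{1,U_l/U_j\}\big)=o(U_j)\quad(l\neq j).
\]
Hence $G(|W^p-\sum_jU_j^p|)=o(W)$. Fix $\theta\in(0,1)$. Then $|w^p-W^p|\ls\theta W^p+\theta^{1-p}|v|^p$. Together with Proposition \ref{prop:K}, this gives for large $\tau$
\begin{equation}\label{eq:pt}
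|v|\le C\theta W+G(\mathcal V|v|),\qquad\mathcal V=C\theta^{1-p}|v|^{p-1},\qquad\|\mathcal V\|_{n-1}\to0 .
\end{equation}
Here and below $C$ does not depend on $\theta$.

Choose $\beta\in(\frac{n-1}p,n-2)$, and $m>p(n-1)$ so large that $\alpha=\beta-\frac{n-1}m>0$. We have $\rho_j^\alpha\asymp\mu_j^\alpha+|x-\xi_j|^\alpha$. Since $\beta<n-2$, the Hardy--Littlewood--Sobolev and Stein--Weiss \cite{SW} inequalities give
\[
\|\rho_j^\alpha Gg\|_m\ls\|\rho_j^\alpha g\|_{m_1},\qquad\frac1{m_1}=\frac1m+\frac1{n-1}.
\]
So for large $\tau$ the operator $Tg=G(\mathcal Vg)$ has norm at most $\frac12$ for each of the norms $\|\rho_j^\alpha g\|_m$. Put $\zeta_j=\sum_{l\ge0}T^lU_j$. Iterating \eqref{eq:pt} gives $|v|\le C\theta\sum_j\zeta_j$, and
\[
\|\rho_j^\alpha\zeta_j\|_m\le2\|\rho_j^\alpha U_j\|_m\ls\mu_j^{\beta-\frac{n-2}2}.
\]
Let $r$ be the conjugate exponent of $m/p$. Our choices give $(n-2)r<n-1<\alpha pr$. By H\"older's inequality,
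\[
G(\zeta_j^p)(x)\ls\mu_j^{\beta p-\frac n2}\big\||x-\cdot|^{2-n}\rho_j^{-\alpha p}\big\|_r\ls\mu_j^{\beta p-\frac n2}\,\mu_j^{n-1-\beta p}\rho_j(x)^{2-n}\ls U_j(x).
\]
Returning to \eqref{eq:pt}, we obtain $|v|\le C\theta W+C\theta^{1-p}\theta^pW\le C\theta W$ for large $\tau$. Since $\theta$ is arbitrary, the proof is complete.
\end{proof}

\section{Convergence}\label{sec:convergence}

\subsection{Convergence of the concentration points}

\begin{lem}\label{lem:motion}
Let $w$ solve \eqref{eq:w} on $[\tau_1,\tau_2]$, with $\dd(w)$ small and $0\le F\le1$ there. Then
\begin{gather}
|\dot\mu_i|+|\dot\xi_i|\ls\mu_i\delta,\qquad\dot F\le-cF^{2q},\label{eq:speed}\\
\int_{\tau_1}^{\tau_2}\mu\delta\,\ud\tau\ls F(\tau_1)^{1-q/2},\qquad|\mu(\tau_2)^2-\mu(\tau_1)^2|\ls F(\tau_1).\label{eq:length}
\end{gather}
\end{lem}

\begin{proof}
Differentiate \eqref{eq:orth} in time. The matrix \eqref{eq:gram}, applied to the vector $(\dot\mu_i/\mu_i,\dot\xi_i/\mu_i)_i$, gives the vector with entries $-\int E'(w)\pa B_i=O(\delta)$. This proves the first bound. Proposition \ref{prop:grad} gives $F^q+\mu^2\ls\delta$. Hence $\delta^2\gtrsim F^{2q}$, $\mu\delta\ls\delta^2F^{-q/2}$ and $\mu^2\delta\ls\delta^2$. The other bounds now follow from \eqref{eq:diss}, since $q<2$.
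\end{proof}

A small bubble may evolve much more slowly than the others. We therefore need an equation for $\mu_i$ whose error, apart from an integrable term, involves only the $i$-th bubble.

\begin{lem}\label{lem:ode}
As $\tau\to\infty$, for $1\le i\le k$,
\[
c_0\frac{\ud}{\ud\tau}\log\mu_i=-c_1h_i\mu_i+\sum_{j\ne i}\mu_i\pa_{\mu_i}I_{ij}+o(\mu_i+e_i)+O(\delta^2).
\]
\end{lem}

\begin{proof}
Let $V=\sum_{j\ne i}U_j$, let $A=\{U_i=\max_jU_j\}$, and put $r_i=\delta+\mu_i+e_i^\gamma$. Define $\tilde v=G(1_ALv)$. By Propositions \ref{prop:K} and \ref{prop:rel}, $|Lv|\ls W^p$. Since $W\ls U_i$ on $A$ and $W\ls V$ on $M\setminus A$,
\[
|\tilde v|\ls U_i,\qquad|v-\tilde v|\ls V .
\]
Also $\|\tilde v\|\ls\|Lv\|_{(p+1)/p}\to0$. We claim that $\|\tilde v\|\ls r_i$.

On $A$ we have $L\tilde v=E'(w)+w^p-\sum_jU_j^p$ and
\begin{equation}\label{eq:onA}
w^p=B_i^p+pB_i^{p-1}\tilde v+O(|\tilde v|^p+U_i^{p-1}V).
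\end{equation}
On $M\setminus A$ we have $L\tilde v=0$ and $B_i^{p-1}|\tilde v|\ls U_i^p$. So on all of $M$,
\[
|L\tilde v-pB_i^{p-1}\tilde v|\ls|E'(w)|+|\tilde v|^p+\rho_iU_i^p+\sum_{j\ne i}(U_iU_j)^{p/2}.
\]
Insert \eqref{eq:onA} in \eqref{eq:orth}, and use $\int_{M\setminus A}W^pU_i\ls e_i$. This gives $\int B_i^{p-1}\tilde v\,\pa B_i=O(e_i+\|\tilde v\|^p)$ for every $\pa$. The claim follows from \eqref{eq:inv}, applied to the single bubble $B_i$ with $\varphi=0$.

We now estimate $R_1,R_2,R_3$ in \eqref{eq:R} again. By \eqref{eq:i2}, $|R_1|\ls\mu_i\|\tilde v\|+o(e_i)$. Since $v=o(W)$, the set $M\setminus A$ contributes $o(1)\int V^pU_i=o(e_i)$ to $R_2$ and $R_3$. By \eqref{eq:i1}, the set $A$ contributes at most
\[
C\int_AU_i^{p-1}(\tilde v^2+V^2)\ls\|\tilde v\|^2+o(e_i).
\]
Thus $R_1+R_2+R_3=O(r_i^2)+o(e_i)$.

Finally, consider the row of the matrix \eqref{eq:gram} that belongs to $\mu_i\pa_{\mu_i}$. We have
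\[
\int W^{p-1}U_iV+\int(W^{p-1}-B_i^{p-1})U_i^2\ls e_i,\qquad\int W^{p-1}|v|U_i\ls\|\tilde v\|+e_i .
\]
So the diagonal entry is $c_0+O(r_i)$, and the other entries of this row are $O(r_i)$. By \eqref{eq:speed},
\[
c_0\frac{\ud}{\ud\tau}\log\mu_i=-\int E'(w)\,\mu_i\pa_{\mu_i}B_i+O(r_i\delta).
\]
Since $r_i^2=O(\delta^2)+o(\mu_i+e_i)$, the lemma follows from \eqref{eq:R}, \eqref{eq:dEW} and Lemma \ref{lem:bubble}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:tube} and \ref{prop:rel} give \eqref{eq:resolution}. By \eqref{eq:diss} and \eqref{eq:F}, $F$ decreases to zero. Since $2q-1=p$, \eqref{eq:speed} implies
\begin{equation}\label{eq:Fup}
F\ls\tau^{-1/p}=\tau^{-\frac{n-2}n}.
\end{equation}
Let $\tau_2\to\infty$ in \eqref{eq:length}. As $1-\frac q2=\frac{n-3}{2(n-2)}$, the centers converge and the two bounds in (i) hold.

Put $\kappa=c_1/c_0$, which equals $\frac4{(n-2)(n-3)}$ by \eqref{eq:const}. Fix a limit point $\xi^*$, and let $m(\tau)$ be the smallest scale among the bubbles that converge to $\xi^*$. Suppose it is attained by the index $i$. For each $j\ne i$, either $\mu_i\le\mu_j$ or $D_{ij}\gtrsim1$. In both cases $\mu_i/D_{ij}\to0$. By Lemma \ref{lem:force}(i), the sum in Lemma \ref{lem:ode} is then at least $ce_i$. So for almost every large $\tau$,
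\[
\frac{\ud}{\ud\tau}\log m\ge-(\kappa h(\xi^*)+o(1))m-C\delta^2 .
\]
Therefore $\tilde m=m\exp(-C\int_\tau^\infty\delta^2)$ satisfies $\tilde m/m\to1$ and $(1/\tilde m)'\le\kappa h(\xi^*)+o(1)$. Since $m\to0$, we conclude that $h(\xi^*)\ge0$ and $\limsup1/(\tau m)\le\kappa h(\xi^*)$.

If only the $i$-th bubble converges to $\xi^*$, then $e_i\ls\mu_i^{(n-2)/2}=o(\mu_i)$. Lemma \ref{lem:ode} now gives the opposite differential inequality as well, and so $1/(\tau\mu_i)\to\kappa h(\xi^*)$.
\end{proof}

\subsection{Sharp rates}

\begin{proof}[Proof of Theorem \ref{thm:laws}]
By Theorem \ref{thm:main}(i), $h_i\ge h_0>0$ for all $i$ and all large $\tau$. Take $\eta$ from Proposition \ref{prop:bal}, and call a time \emph{balanced} if $\delta\le\eta\mu$. At a large unbalanced time, \eqref{eq:F} gives
\begin{equation}\label{eq:unbal}
F\ls\delta,\qquad\mu\delta\ls\delta^2 .
\end{equation}
Let $\tau'\in[\tau,\infty]$ be the first balanced time from $\tau$ on. By \eqref{eq:speed}, \eqref{eq:unbal} and Proposition \ref{prop:bal},
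\[
\mu(\tau)\le\mu(\tau')+CF(\tau)\ls F(\tau),
\]
where $\mu(\infty)=0$. Together with $F^q\ls\delta$, this gives $\mu\delta\ls\delta^2F^{1-q}$. Hence
\begin{equation}\label{eq:tail}
\mu\ls F,\qquad\int_\tau^\infty\mu\delta\ls F(\tau)^{2-q}.
\end{equation}

\emph{Case 1: all large times are unbalanced.} By \eqref{eq:unbal}, $\dot F\le-cF^2$, so $\mu\ls F\ls1/\tau$. Also $|\xi_i-\xi_i^*|\ls\int_\tau^\infty\delta^2\ls1/\tau$. By Theorem \ref{thm:main}(ii), $\mu_i\gtrsim1/\tau$. If two limit points were equal, the corresponding $\va_{ij}$ would not tend to zero. So the limit points are distinct, and (a) follows from Theorem \ref{thm:main}(ii).

\emph{Case 2: there are arbitrarily large balanced times.} Let $T$ be one of them, and put $m=F(T)$. By Proposition \ref{prop:bal}, at time $T$ there is a pair with $\mu_i\asymp\mu_j\asymp\va_{ij}\asymp m$. This forces $|\xi_i-\xi_j|\asymp m^{2-q}$. If $T$ is large, it follows that $\xi_i^*=\xi_j^*$. So these two centers must still travel a distance comparable to $m^{2-q}$. For any $\ell>0$, the Cauchy--Schwarz inequality on $[T,T+\ell]$ and \eqref{eq:tail} give
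\[
m^{2-q}\ls\int_T^\infty\mu\delta\ls m(\ell m)^{1/2}+F(T+\ell)^{2-q}.
\]
Take $\ell=c_2m^{-p}$ with $c_2$ small. Since $\frac{3-p}2=2-q$, the first term on the right can be absorbed, and we get
\begin{equation}\label{eq:slow}
F(T+c_2m^{-p})\ge c_3m .
\end{equation}
The interval $[T+\frac12c_2m^{-p},T+c_2m^{-p}]$ contains a balanced time. Otherwise \eqref{eq:unbal} and \eqref{eq:slow} would give $m\gtrsim\int_T^\infty\delta^2\gtrsim m^{2-p}$, which is false for small $m$.

By iteration we obtain balanced times $T_l\to\infty$ such that $m_l=F(T_l)$ satisfies
\[
T_{l+1}-T_l\ge\tfrac12c_2m_l^{-p},\qquad m_{l+1}\ge c_3m_l .
\]
For $\tau\in[T_{l+1},T_{l+2}]$ it follows that $F(\tau)\ge c_3^2m_l\gtrsim\tau^{-1/p}$. With \eqref{eq:Fup}, this proves $F\asymp\tau^{-1/p}$.

Now let $\tau$ be any large time, and put $m=F(\tau)$. For a fixed large $A$, we have $F\asymp m$ on $[\tau,\tau+A/m]$, since $1/m=o(\tau)$. This interval contains a balanced time, for otherwise \eqref{eq:unbal} would give $m\gtrsim Am$. On the same interval, $\int\delta\ls A^{1/2}$. By \eqref{eq:speed}, every $\mu_i$ and every $\va_{ij}$ changes there by at most a bounded factor. So the conclusion of Proposition \ref{prop:bal} holds at time $\tau$, with larger constants. This is (b), because $(2-q)/p=\frac{n-3}n$.
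\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sup}]
If $k=0$, then $\Lambda$ is bounded. Otherwise let $m=\min_{i\ge1}\mu_i$. We have $B_i=(1+O(\rho_i))U_i$ and $U_iU_j\ls\va_{ij}m^{2-n}$ for $i\neq j$. Hence $\max W=(1+o(1))\big(\frac{n-2}m\big)^{\frac{n-2}2}$, and so $\Lambda=(1+o(1))\frac{2(n-2)}{nm}$. It remains to apply Theorems \ref{thm:main} and \ref{thm:laws}, together with $\tau=(\frac n2+o(1))|\log(T^*-t)|$.
\end{proof}

\section{Existence of separated and colliding bubbles}\label{sec:exist}

The construction is a shooting argument, with the energy serving as the exit function.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Shrinking the given open sets, we may assume that they have disjoint closures and that $h\ge h_0>0$ on them. Let $\eta$ be as in Proposition \ref{prop:bal}. Fix $\eta_0\in(0,\eta)$ so small that Section \ref{sec:grad} and Lemma \ref{lem:motion} apply when $\dd\le\eta_0$.

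\emph{Step 1. Two coordinates.} For $\dd(w)\le\eta_0$ define, using the parameters $z(w)$,
\[
P(w)=\big(\langle v,\psi_l\rangle\big)_l,\qquad\chi(w)=\max_{1\le i<j\le k}\va_{ij}/\mu .
\]
Suppose that $h_i\ge h_0$ for all $i$. If $P(w)=0$, then Taylor's formula, \eqref{eq:coer} and Lemma \ref{lem:W} give
\[
F\ge E(W)-E_*-C(\mu+\va^\gamma)^2\ge c\mu-C\va .
\]
Recall that $\va_{i0}=o(\mu)$. Together with Proposition \ref{prop:bal}, this shows that if $\eta_0$ is small, there is $\theta>0$ such that
\begin{equation}\label{eq:two}
\chi\le\theta\ \Longrightarrow\ \delta>\eta\mu,\qquad\qquad\chi\le\theta\text{ and }P=0\ \Longrightarrow\ F>0 .
\end{equation}

\emph{Step 2. The initial data.} Let $w_{z,\alpha}=W_z+\sum_l\alpha_l\psi_l$ with $|\alpha|\le\alpha_0$. We fix $\alpha_0$ small, and take $\mu(z)+\va(z)$ small in terms of $\alpha_0$. Then $w_{z,\alpha}$ is smooth and positive, $\dd(w_{z,\alpha})<\eta_0/4$, and $z(w_{z,\alpha})$ lies within distance $C|\alpha|$ of $z$. The $\psi_l$ are almost orthogonal to each other and to the $\pa B_i$, and the form in \eqref{eq:coer} is uniformly negative on their span. Hence
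\begin{equation}\label{eq:data}
F(w_{z,\alpha})\le C\mu(z)-c\va(z)-c|\alpha|^2,\qquad P(w_{z,\alpha})\cdot\alpha>0\quad\text{for }|\alpha|=\alpha_0 .
\end{equation}
In particular $F(w_{z,\alpha})<0$ for $|\alpha|=\alpha_0$.

\emph{Step 3. The exit time.} Solve \eqref{eq:w} with these data. This amounts to solving \eqref{eq:u} and using \eqref{eq:change} with $n/2$ in place of $T^*$. By Lemma \ref{lem:ext}, the solution continues as long as $\|w\|_{p+1}$ stays away from zero. On compact time intervals it depends continuously on the data, by the comparison principle and the derivative bounds. Let $\sigma\in[0,\infty]$ be the first time at which $F\le0$.

We claim that $\dd(w)<\eta_0/2$ up to time $\sigma$. Indeed, $\dd$ is $1$-Lipschitz in $L^{p+1}$, and
\[
\|w(\tau_2)-w(\tau_1)\|_{p+1}^q\le\|w^q(\tau_2)-w^q(\tau_1)\|_2\ls\int_{\tau_1}^{\tau_2}\delta .
\]
While $\eta_0/4\le\dd\le\eta_0/2$, Proposition \ref{prop:grad} gives $\delta\gtrsim\eta_0^2$. So crossing this range lowers $F$ by a fixed amount, which exceeds $F(0)$ when $\mu(z)$ is small. This proves the claim.

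By \eqref{eq:length}, up to time $\sigma$ the centers move by $o(1)$ and $\mu=o(1)$, as $\mu(z)\to0$. Since $k\ge1$, Proposition \ref{prop:grad} gives $\delta>0$, so $F$ is strictly decreasing. Therefore $\sigma$ is a continuous function of the data, with values in $[0,\infty]$.

If $\sigma=\infty$, then $w$ is global and $\|w\|_{p+1}\asymp1$. By Lemma \ref{lem:ext}, $T^*=n/2$, so $w$ is the function in \eqref{eq:change}. Propositions \ref{prop:K} and \ref{prop:grad} give $\dd(w(\tau))\to0$. Thus Proposition \ref{prop:rel} and Section \ref{sec:convergence} apply to this solution.

\emph{Step 4. Proof of (a).} Let $z$ have fixed centers $x_i\in O_i$ and a common small scale. Up to time $\sigma$ the centers stay in compact subsets of the $O_i$, so $\chi\ls\mu^{n-3}<\theta$. For $T>0$, consider the continuous map $\alpha\mapsto P(w(\min\{T,\sigma\}))$. On $|\alpha|=\alpha_0$ we have $\sigma=0$ and $P\cdot\alpha>0$. So this map has a zero $\alpha_T$. By \eqref{eq:two}, $F>0$ at time $\min\{T,\sigma\}$, and hence $\sigma(\alpha_T)>T$. Any limit point of $\alpha_T$ as $T\to\infty$ has $\sigma=\infty$. The corresponding solution has $\xi_i^*\in O_i$, as required.

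\emph{Step 5. Proof of (b).} Now $k=2$. We first show that there is $\theta_1>0$ with the following trapping property. If at some time $\tau_0\le\sigma$
\begin{equation}\label{eq:trap}
F_++\mu<\theta_1|\xi_1-\xi_2|^{\frac{n-2}{n-3}},
\end{equation}
then $\chi<\theta$ from time $\tau_0$ up to time $\sigma$. Let $d_0=|\xi_1-\xi_2|(\tau_0)$, and note that
\[
\chi\le\mu^{n-3}|\xi_1-\xi_2|^{2-n}.
\]
As long as $\chi\le\theta$, \eqref{eq:two} and \eqref{eq:speed} give $|\dot\mu_i|+|\dot\xi_i|\ls\delta^2$. So the parameters move by at most $CF_+(\tau_0)$. Thus $\mu\le C\theta_1d_0^{(n-2)/(n-3)}$ and $|\xi_1-\xi_2|\ge d_0/2$, whence $\chi\le C\theta_1^{n-3}<\theta$ for small $\theta_1$. The trapping property follows by continuity.

Take $x_1,x_2$ near a fixed point of $O$, at distance $d$ from each other. Let $z_\lambda$ have centers $x_1,x_2$ and scales
\[
\mu_1=\mu_2=\lambda\,d^{\frac{n-2}{n-3}},\qquad\lambda_0\le\lambda\le1/\lambda_0 .
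\]
We fix $\lambda_0$ small and then take $d$ small. The data $w_{z_\lambda,\alpha}$ have $\chi\asymp\lambda^{n-3}$. By \eqref{eq:data}:
\begin{itemize}
\item if $|\alpha|=\alpha_0$, then $\sigma=0$ and $P\cdot\alpha>0$;
\item if $\lambda=1/\lambda_0$, then $\sigma=0$ and $\chi>\theta$;
\item if $\lambda=\lambda_0$, then \eqref{eq:trap} holds at time $0$, so $\chi<\theta$ up to time $\sigma$.
\end{itemize}
For $T>0$, consider the continuous map
\[
(\alpha,\lambda)\mapsto(P,\chi-\theta)\big(w(\min\{T,\sigma\})\big).
\]
On the boundary of the parameter set, its linear homotopy to $(\alpha,\lambda-1)$ never vanishes. So it has a zero $(\alpha_T,\lambda_T)$. By \eqref{eq:two}, this solution has $\sigma>T$, and $\chi=\theta$ at time $T$.

Let $(\alpha_\infty,\lambda_\infty)$ be a limit point as $T\to\infty$. Its solution has $\sigma=\infty$ and $\xi_1^*,\xi_2^*\in O$. Suppose that $\xi_1^*\ne\xi_2^*$. Since $F+\mu\to0$, \eqref{eq:trap} holds at some time $\tau_0$. By continuity it also holds at time $\tau_0$ for some $(\alpha_T,\lambda_T)$ with $T>\tau_0$. The trapping property then gives $\chi<\theta$ at time $T$, a contradiction. Hence $\xi_1^*=\xi_2^*$, and this solution satisfies Theorem \ref{thm:laws}(b).
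\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{A14} S. Almaraz, The asymptotic behavior of Palais--Smale sequences on manifolds with boundary. \emph{Pacific J. Math.} 269 (2014); arXiv:1508.01058.

\bibitem{A15} S. Almaraz, Convergence of scalar-flat metrics on manifolds with boundary under a Yamabe-type flow. \emph{J. Differential Equations} 259 (2015); arXiv:1206.1184.

\bibitem{AC} I. Athanasopoulos and L. Caffarelli, Continuity of the temperature in boundary heat control problems. \emph{Adv. Math.} 224 (2010).

\bibitem{Ba} A. Bahri, \emph{Critical points at infinity in some variational problems}. Pitman Research Notes in Mathematics 182, Longman, 1989.

\bibitem{BC} A. Bahri and J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain. \emph{Comm. Pure Appl. Math.} 41 (1988).

\bibitem{B02} S. Brendle, A generalization of the Yamabe flow for manifolds with boundary. \emph{Asian J. Math.} 6 (2002).

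\bibitem{B05} S. Brendle, Convergence of the Yamabe flow for arbitrary initial energy. \emph{J. Differential Geom.} 69 (2005).

\bibitem{CM} H. Chen and L. Ma, A sharp convergence criterion for a Yamabe-type flow. arXiv:2611.36833.

\bibitem{Ch} P. Cherrier, Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes. \emph{J. Funct. Anal.} 57 (1984).

\bibitem{D} O. Druet, From one bubble to several bubbles: the low-dimensional case. \emph{J. Differential Geom.} 63 (2003).

\bibitem{DHR} O. Druet, E. Hebey and F. Robert, \emph{Blow-up theory for elliptic PDEs in Riemannian geometry}. Princeton University Press, 2004.

\bibitem{DL} G. Duvaut and J.-L. Lions, \emph{Les in\'equations en m\'ecanique et en physique}. Dunod, 1972.

\bibitem{GK} V. A. Galaktionov and J. R. King, Fast diffusion equation with critical Sobolev exponent in a ball. \emph{Nonlinearity} 15 (2002).

\bibitem{JX23} T. Jin and J. Xiong, Bubbling and extinction for some fast diffusion equations in bounded domains. \emph{Trans. Amer. Math. Soc. Ser. B} 10 (2023); arXiv:2008.01311.

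\bibitem{JX24} T. Jin and J. Xiong, Extinction profiles for the Sobolev critical fast diffusion equation in bounded domains. I. One bubble dynamics. arXiv:2407.06757.

\bibitem{JXY} T. Jin, J. Xiong and X. Yang, Stability of the separable solutions for a nonlinear boundary diffusion problem. \emph{J. Math. Pures Appl.} 183 (2024).

\bibitem{JXZ} T. Jin, J. Xiong and N. Zhou, {\L}ojasiewicz--Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains. arXiv:2608.30173.

\bibitem{KM} K. Kim and F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation. arXiv:2601.12517.

\bibitem{KMu} S. Kim and M. Musso, Infinite-time blowing-up solutions to small perturbations of the Yamabe flow. \emph{Adv. Math.} 443 (2024).

\bibitem{MRS} A. Malchiodi, M. Rupflin and B. Sharp, {\L}ojasiewicz inequalities near simple bubble trees. arXiv:2007.07017.

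\bibitem{Ma} M. Mayer, A scalar curvature flow in low dimensions. \emph{Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{PV} A. Pistoia and G. Vaira, Clustering phenomena for linear perturbation of the Yamabe equation. arXiv:1511.07028.

\bibitem{SS} H. Schwetlick and M. Struwe, Convergence of the Yamabe flow for ``large'' energies. \emph{J. Reine Angew. Math.} 562 (2003).

\bibitem{SWZ} Y. Sire, J. Wei and Y. Zheng, Extinction behaviour for the fast diffusion equations with critical exponent and Dirichlet boundary conditions. \emph{J. London Math. Soc.} 106 (2022); arXiv:2006.01308.

\bibitem{SW} E. M. Stein and G. Weiss, Fractional integrals on $n$-dimensional Euclidean space. \emph{J. Math. Mech.} 7 (1958).

\bibitem{T} M. E. Taylor, \emph{Partial differential equations II}. Second edition, Springer, 2011.

\end{thebibliography}

\end{document}
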